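\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareFontEncoding{OT2}{}{}
\DeclareTextFontCommand{\textcyr}{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont}
\newcommand{\Sh}{\textcyr{Sh}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\dv}{\mathrm{div}}

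\begin{document}

\title{The Chow group of zero-cycles of intersections of two quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset \PP^n$, $n\geq 4$, be a smooth intersection of two quadrics over a number field. We prove that the group $A_0(X)$ of zero-cycles of degree zero is finite, and we determine it from local data. For $n=4$ this gives the exact sequence conjectured by Colliot-Th\'el\`ene and Sansuc, for all del Pezzo surfaces of degree four. For $n\geq 5$ the group $A_0(X)$ is the direct sum of the local groups. No rational point and no unproved hypothesis is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective geometrically rational variety over a number field $k$, and let $A_0(X)\subset \CH_0(X)$ be the group of classes of zero-cycles of degree zero. For a place $v$ we write $X_v=X\times_k k_v$. The Brauer--Manin pairing gives a complex
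\begin{equation}\label{complex}
A_0(X)\longrightarrow \bigoplus_v A_0(X_v)\longrightarrow \Hom(\Br(X),\Q/\Z).
\end{equation}
It is expected that $A_0(X)$ is finite and that \eqref{complex} is exact. Suppose $X$ is a surface, and let $S$ be the torus with character group $\Pic(\overline X)$. Then finiteness is known \cite{CT83}. Colliot-Th\'el\`ene and Sansuc \cite{CTS81} conjectured in 1981 that \eqref{complex} is exact and that the kernel of its first map is $\Sh^1(k,S)$.

Salberger \cite{Sal} proved their conjecture for conic bundles over $\PP^1$. Harpaz and Wittenberg \cite{HW} proved the exactness of \eqref{complex} for many fibrations, but their theorem does not concern the kernel of the first map or the finiteness of $A_0(X)$. A smooth intersection of two quadrics in $\PP^n$ \emph{with a rational point} is birational to a quadric fibration over $\PP^1$. For such a variety the case $n=4$ is covered by \cite{Sal}, and finiteness for $n=5$ by \cite{CTSk}; see \cite{CTSSD,PS} for results when $n$ is larger. Without a rational point this fibration is not available. In that generality Creutz and Viray \cite{CV} showed that there is always a zero-cycle of degree two.

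The purpose of this paper is to settle these questions for all smooth intersections of two quadrics of dimension at least two.

\begin{theorem}\label{main}
Let $k$ be a number field and let $X\subset\PP^n_k$, $n\geq 4$, be a smooth complete intersection of two quadrics. Then $A_0(X)$ is finite. Moreover:
\begin{enumerate}[(a)]
\item If $n=4$, there is an exact sequence
$$0\to \Sh^1(k,S)\to A_0(X)\to \bigoplus_v A_0(X_v)\to \Hom(\Br(X),\Q/\Z).$$
\item If $n\geq 5$, the map $A_0(X)\to\bigoplus_v A_0(X_v)$ is an isomorphism.
\item If $n\geq 6$, then $A_0(X)\cong\bigoplus_v(\Z/2\Z)^{s_v-1}$. Here $v$ runs through the real places with $X(k_v)\neq\emptyset$, and $s_v$ is the number of connected components of $X(k_v)$.
\end{enumerate}
\end{theorem}

In \S\ref{sec:field} we identify, over any field of characteristic zero, the classes of even degree in $\CH_0(X)$ with the Chow group of the variety of lines on the quadrics containing $X$. In \S\ref{sec:local} we study the local groups. In \S\ref{sec:exact} we prove the exactness of \eqref{complex} and part (a). The hardest point is the injectivity in (b), proved in \S\ref{sec:inj}. There a locally trivial class is moved close to a base point at all bad places. Its vanishing then follows from the existence of a zero-cycle of degree one on a torsor under a family of tori. So we are led to the problem studied by Wei \cite{Wei} for norm one tori, that of computing the unramified Brauer group of such a torsor. For our torsor this group consists of constant classes.

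We write $W^c$ for a smooth compactification of a smooth variety $W$, and $\Br_0(W)$ for the image of the Brauer group of the ground field. We use freely that a zero-cycle on a smooth projective variety can be moved into any dense open subset.

\section{The Chow group of $X$ when $k$ is any field of characteristic zero}\label{sec:field}

Let $V$ be a $k$-vector space of dimension $n+1\geq 5$, and let $X\subset\PP(V)$ be the smooth complete intersection $q_0=q_1=0$. Let $K=k(\lambda)$ be the function field of $\PP^1$, and put $q=q_0+\lambda q_1$. For $t\in\PP^1$ let $Q_t$ be the corresponding quadric. It has rank at least $n$, and it is smooth for almost all $t$.

The variety $X$ is rational over any field over which it contains a line, and a smooth section of $X$ by a $\PP^4$ contains $16$ lines. Hence
\begin{equation}\label{sixteen}
16\,A_0(X)=0 .
\end{equation}

As in \cite{CV}, we consider
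$$Y=\{(t,\ell)\in\PP^1\times\Gr(2,V):\ \ell\subset Q_t\},\qquad \pi:Y\to\PP^1 .$$
This variety is smooth. Indeed, $\pi$ is smooth at $(t,\ell)$ unless $\ell$ passes through a singular point $o$ of $Q_t$. In that case the differential in $\ell$ of the three equations has corank one, and the missing direction is supplied by varying $t$, because $o\notin X$. If $Q_t$ is smooth, the fibre $Y_t$ is a projective homogeneous variety, and so it is rational as soon as it has a rational point.

Let $H$ be the Hilbert scheme of two points of $X$, and let $X^{(d)}$ be the $d$-th symmetric power. The map $(t,\ell)\mapsto\ell\cap X$ identifies the open subset of $Y$ where $\ell\not\subset X$ with an open subset of $H$. The fibres of $H\to X^{(2)}$ are projective spaces. Hence $\CH_0(Y)=\CH_0(H)=\CH_0(X^{(2)})$. Sending a pair of points to their sum gives a homomorphism
$$\alpha:\CH_0(Y)\to\CH_0(X),$$
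which doubles the degree.

Let $N\subset K^\times$ be the subgroup generated by the norms from the finite extensions of $K$ over which $q$ has Witt index at least $2$. Let $N'\subset K^\times$ be the group of functions $f$ such that $\dv(f)=\pi_*\eta$ for some zero-cycle $\eta$ on $Y$. The next lemma follows the description of the Chow group of a quadric fibration in \cite{CTSk}.

\begin{lemma}\label{norms}
Suppose $n=4$ or $k$ is a $p$-adic field. Then $f\mapsto[\eta]$ is a well-defined surjection $N'\to A_0(Y)$, and its kernel contains $N$.
\end{lemma}

\begin{proof}
We first show that $A_0(Y_t)=0$ for each closed point $t$. Recall that $A_0$ vanishes for Severi--Brauer varieties and smooth quadrics (see \cite{CM}). Suppose $Q_t$ is smooth. If $n=4$, then $Y_t$ is a Severi--Brauer threefold. If $k$ is $p$-adic, the form defining $Q_t$ is the sum of a hyperbolic plane and a form $q'$. Then $Y_t$ and the quadric $q'=0$ have points over the same fields, so they are stably birational.

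Suppose $Q_t$ is a cone with vertex $o$ over a smooth quadric $Q'$. A line of $Q_t$ missing $o$ spans with $o$ a plane in $Q_t$, and the lines of this plane form a $\PP^2$. So every zero-cycle on $Y_t$ can be moved to the variety of lines through $o$, which is $Q'$.

Thus the class of $\eta$ depends only on the divisor $\pi_*\eta$, and we get the surjection. Let $f=N_{L/K}(g)$, where $q_L$ has Witt index at least $2$. The smooth projective curve with function field $L$ maps to $Y$ over $\PP^1$, and we can take for $\eta$ the image of $\dv(g)$.
\end{proof}

\begin{lemma}\label{four}
If $n=4$, then $\alpha$ is injective.
\end{lemma}

\begin{proof}
We use the Clifford modules attached to the points of $X$ (compare \cite{Ku}). Let $C_0\oplus C_1$ be the Clifford algebra of $q$ over $k[\lambda]$. Then $A=C_0\otimes K$ is central simple of degree $4$, and the generic fibre of $\pi$ is its Severi--Brauer variety. Hence $\Nrd(A^\times)\subset N$.

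A point of $X$ is given by a nonzero vector $x$ with $x^2=0$ in the Clifford algebra. Put $I_x=C_1x\subset C_0$. Complete $x$ to a basis of $V$ in which it comes last. Then $I_x$ is spanned by the even monomials containing $x$, so it is a direct summand of rank $8$ of the $k[\lambda]$-module $C_0$. The $I_x$ form a family of left $C_0$-modules which is flat over $X$. Tensoring with this family and pushing forward gives a homomorphism
$$\iota:\CH_0(X)\to K_0(X)\to G_0(C_0),\qquad [x]\mapsto[I_x],$$
where $G_0(C_0)$ is the Grothendieck group of finitely generated left modules.

Let $y=(t,\ell)$ be a rational point of $Y$ such that $t\neq\infty$ and $\ell\cap X$ consists of two distinct geometric points $x,x'$. Let $T_y$ be the cokernel of $I_x\oplus I_{x'}\to C_0$, a map which is defined over $k$. The element $xx'+x'x$ is a nonzero constant times $\lambda-t$. So $T_y$ is killed by $\lambda-t$, and a comparison of ranks shows that the map is injective. The even monomials containing neither $x$ nor $x'$ give a basis of $T_y$, so $\dim T_y=4$. For a closed point $y$ of the same kind, we do this over $k(y)$ and restrict scalars. We obtain
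$$[T_y]=\deg(y)[C_0]-\iota(\alpha(y))\quad\text{in } G_0(C_0),$$
and the cycle on $\A^1$ of the $k[\lambda]$-module $T_y$ is $4\pi_*(y)$.

Let $\eta=\sum n_y\,y$ be in the kernel of $\alpha$. It has degree zero, and we may assume that all its points are as above. Then $\sum n_y[T_y]=0$ in $G_0(C_0)$. By the localization sequence, the class of $\sum n_y[T_y]$ in the Grothendieck group of torsion $C_0$-modules is the boundary of some $a\in K_1(A)$. The cycle on $\A^1$ of this boundary is $4\,\dv(\Nrd(a))$. So $\pi_*\eta=\dv(\Nrd(a))$ on $\A^1$, and hence on $\PP^1$, since both sides have degree zero. Lemma \ref{norms} gives $[\eta]=0$.
\end{proof}

\begin{proposition}\label{alpha}
For every $n\geq 4$, the map $\alpha$ is an isomorphism from $\CH_0(Y)$ onto the group of classes of even degree in $\CH_0(X)$. In particular $A_0(Y)\cong A_0(X)$.
\end{proposition}

\begin{proof}
For an effective cycle $w=x_1+\dots+x_d$ on $X$, written in terms of geometric points, let $\rho(w)=\sum_{i<j}\{x_i,x_j\}$. This is a zero-cycle on $X^{(2)}$, and $\alpha(\rho(w))=(d-1)w$. Also $2w$ is the image under $\alpha$ of a cycle on the diagonal. So $w$ lies in the image of $\alpha$ when $d$ is even. This determines the image.

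We claim that for an effective cycle $\eta$ of degree $m$ on $H$,
\begin{equation}\label{pair}
\rho(\alpha(\eta))=(2m-1)\eta\quad\text{in }\CH_0(X^{(2)}).
\end{equation}
First let $m=2$. Both sides are given by correspondences from the Hilbert scheme of two points of $H$, which is smooth and projective. It is enough to compare them at its generic point. There the four points of $\alpha(\eta)$ lie on a smooth surface $\Sigma=X\cap\PP^4$. Both sides are then cycles on $\Sigma^{(2)}$ with the same image $3\alpha(\eta)$ on $\Sigma$, so they are rationally equivalent by Lemma \ref{four}. For general $\eta=y_1+\dots+y_m$ there is an identity of cycles
$$\rho(\alpha(\eta))=\sum_{i<j}\rho(\alpha(y_i+y_j))-(m-2)\eta .$$
Apply the case $m=2$ over the field of definition of each pair $\{y_i,y_j\}$ and push forward. This shows that the sum over $i<j$ is equivalent to $3(m-1)\eta$, and \eqref{pair} follows.

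Now let $\eta,\eta'$ be effective, with $\alpha(\eta)$ rationally equivalent to $\alpha(\eta')$. There are an effective cycle $c$ and a morphism $\PP^1\to X^{(d)}$ joining $\alpha(\eta)+c$ to $\alpha(\eta')+c$. After doubling $c$, we can write $c=\alpha(\theta)$ with $\theta$ effective. Since $\rho$ is given by a morphism of symmetric powers, \eqref{pair} shows that $\eta-\eta'$ is killed by $2m-1$, where $m=\deg(\eta+\theta)$. We may add to $\theta$ a cycle of degree $4$, because a quadratic form of dimension at least $4$ acquires Witt index at least $2$ over a tower of at most two quadratic extensions. So $\eta-\eta'$ is also killed by $2m+7$, and it is zero.
\end{proof}

\section{The case that $k$ is a $p$-adic field}\label{sec:local}

The prime $p=2$ is allowed in this section. For the quadric fibrations which arise when $X(k)\neq\emptyset$, see \cite{CTSk,PS}.

\begin{proposition}\label{local}
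Let $k$ be a finite extension of $\Q_p$. Then $A_0(X)$ is finite if $n=5$, and $A_0(X)=0$ if $n\geq 6$.
\end{proposition}

\begin{proof}
By Lemma \ref{norms} and Proposition \ref{alpha}, the group $A_0(X)$ is a quotient of $N'/N$. By Leep's theorem \cite{Le}, every quadratic form in at least $9$ variables over a finite extension $L$ of $K$ is isotropic. This has the following consequence.

\smallskip
$(*)$ \emph{Let $\varphi$ be a nondegenerate form of dimension at least $5$ over $L$. Then every $f\in L^\times$ is a norm from a finite extension of $L$ over which $\varphi$ is isotropic.}
\smallskip

\noindent Indeed, we may assume that $\varphi$ is anisotropic. The form $\varphi\perp -f\varphi$ is isotropic, so $f=\varphi(u)/\varphi(u')$ for some vectors $u,u'$. On a plane containing them, $\varphi$ is a multiple of the norm form of a quadratic extension, and this extension does what is required.

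If $n\geq 6$, we apply $(*)$ to $q$, and then to the complement of a hyperbolic plane in $q$. This gives $N=K^\times$.

Let $n=5$. Let $\delta$ be the signed discriminant of $q$, which is not a square, and let $E=K(\sqrt\delta)$. The even Clifford algebra $A$ of $q$ is a biquaternion algebra over $E$ with Albert form $q_E$. It has an involution which acts on $E$ as the nontrivial automorphism of $E/K$. Let $U$ be the \'etale double cover, with function field $E$, of the set of $t$ such that $Q_t$ is smooth.

Let $f\in N'$. The class of $A$ is unramified on $U$, and its value at a point $P$ above $t$ is split by the residue field of every point of $Y_t$. So this value is killed by $\mathrm{ord}_P(f)$. Hence $(f)\cup[A]\in H^3(E,\Z/2\Z)$ has no residue on $U$, and it comes from the finite group $H^3_{\text{\'et}}(U,\Z/2\Z)$. It is therefore enough to prove that
$$f\in K^\times,\quad (f)\cup[A]=0\quad\Longrightarrow\quad f\in N .$$

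The $12$-dimensional form $\langle1,-f\rangle\otimes q_E$ lies in $I^3$ and has Arason invariant $(f)\cup[A]=0$. So it lies in $I^4$, and it is hyperbolic. The group of similarity factors of $q_E$ is $E^{\times2}\,\Nrd(A^\times)$ by \cite[(16.6)]{KMRT}. Moreover $E^{\times2}\subset\Nrd(A^\times)$ by $(*)$, because $A$ has index at most $2$ over any field over which $q_E$ is isotropic. Hence $f=\Nrd(u)$ for an element $u$ of the division algebra $D$ similar to $A$.

We now use an argument in the style of Yanchevski\u{\i}'s work on unitary Whitehead groups. The algebra $D$ has degree $d\in\{1,2,4\}$, and it also has a unitary $E/K$-involution. Its symmetric elements form a $K$-vector space of dimension $d^2$. We look for a symmetric $s\neq0$ such that the reduced characteristic polynomial of $su$ has its coefficients in $K$. The constant term always lies in $K$, so we must solve homogeneous equations in $s$ of degrees $1,\dots,d-1$. This is clearly possible if $d\leq 2$. If $d=4$, the linear and quadratic equations hold on a projective line, by Leep's theorem. The cubic equation has a solution on this line over an extension of degree $1$ or $3$. Since $f^4\in N$, we may replace $K$ by this extension. As $f=\Nrd(su)/\Nrd(s)$, it remains to show that $\Nrd(a)\in N$ for every $a\in D^\times$ whose reduced characteristic polynomial has its coefficients in $K$.

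The minimal polynomial of such an $a$ over $E$ has its coefficients in $K$. Let $e$ be its degree and let $M=K(a)$. Then $D\otimes_KM$ is similar to a division algebra of degree $d/e$ with a unitary involution. A general symmetric element of this algebra generates an extension $M'/M$ of degree $d/e$ such that $M'\otimes_KE$ is a field splitting $A$. We have $\Nrd(a)=N_{M'/K}(a)$.

The form $q$ is hyperbolic over $M'(\sqrt\delta)$. So the anisotropic part of $q_{M'}$ is $\langle1,-\delta\rangle\otimes\psi$ for some form $\psi$, and the discriminant shows that $\dim\psi$ is $1$ or $3$. In the first case $q_{M'}$ has Witt index $2$, and we are done. In the second case $q_{M'}$ has codimension $2$ in a form $\varphi$ similar to a $3$-fold Pfister form. Then $q$ has Witt index at least $2$ over any field over which $\varphi$ is isotropic, and we conclude by $(*)$.
\end{proof}

\section{The exact sequence when $k$ is a number field}\label{sec:exact}

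\subsection{Known results}\label{known}
We will use the following three results.

\smallskip
(I) \cite[Theorem 1.4]{HW}. Let $W$ be a smooth projective geometrically integral variety over a number field. Suppose it has a dominant rational map to a projective space, whose generic fibre is birational to a homogeneous space of a connected linear group with connected geometric stabilizers. Then the complex
$$\varprojlim_m\CH_0(W)/m\to\prod_v\varprojlim_m\CH_0'(W_v)/m\to\Hom(\Br(W),\Q/\Z)$$
is exact. Here $\CH_0'$ is $\CH_0$ at the finite places, and is the quotient of $\CH_0$ by the norms from $\mathbb{C}$ at the infinite places. In particular, if $\Br(W)=\Br_0(W)$ and each $W_v$ has a zero-cycle of degree one, then so does $W$.

\smallskip
(II) \cite{CTS81,CT83}. Let $\Sigma$ be a smooth projective geometrically rational surface over $k$, and let $S$ be the torus with character group $\Pic(\overline\Sigma)$. There is a characteristic map $\Phi:A_0(\Sigma)\to H^1(k,S)$, compatible with restriction and corestriction. If $k$ is a local field or a number field, then $\Phi$ is injective and $A_0(\Sigma)$ is finite. If $k$ is $p$-adic and $\Sigma$ has good reduction, then $A_0(\Sigma)=0$.

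\smallskip
(III) \cite{CV}. Over a number field, $X$ has a zero-cycle of degree $2$. By Proposition \ref{alpha}, every dense open subset of $Y$ therefore has a closed point of odd degree.

\smallskip
We need the map $\Phi$ in families. Let $\Sigma\to B$ be a smooth projective family of geometrically rational surfaces. Let $Z,Z'\subset\Sigma$ be finite and flat over $B$, of the same degree. For a line bundle $L$ on $\Sigma$, form the line bundle $N_{Z/B}(L)\otimes N_{Z'/B}(L)^{-1}$ on $B$. The scalar automorphisms of $L$ act trivially on it. So we obtain an extension of the sheaf $\Pic_{\Sigma/B}$ by $\G_m$. Its splittings form a torsor
$$\T(Z,Z')\to B$$
under the torus with character group $\Pic_{\Sigma/B}$. With a suitable choice of sign, the class of the fibre at a point $b$ is $\Phi(Z_b-Z'_b)$.

Over a field this torsor has an explicit form. Let $D$ be the free abelian group on a finite Galois-stable set of curves which miss $Z\cup Z'$ and generate $\Pic(\overline\Sigma)$. Then
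\begin{equation}\label{explicit}
\T(Z,Z')=\{x\in\Hom(D,\G_m):\ x(\dv(g))=g(Z)/g(Z')\text{ whenever }\dv(g)\in D\}.
\end{equation}

\subsection{Construction of zero-cycles}

Note that $A_0(X_v)=0$ for almost all $v$, by \cite{KS}.

\begin{theorem}\label{exact}
Let $k$ be a number field.
\begin{enumerate}[(a)]
\item For every $n\geq4$, the complex \eqref{complex} is exact.
\item If $n=4$, then $\Phi$ identifies the kernel of $A_0(X)\to\bigoplus_vA_0(X_v)$ with $\Sh^1(k,S)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Z\subset X\times H$ be the universal subscheme. It is the blow-up of $X\times X$ along the diagonal, and it is a double cover of $H$. Pulling back to $Z$ and taking the norm to $H$ gives maps $\alpha^*$ on Picard groups and on Brauer groups. We have a decomposition of Galois modules
\begin{equation}\label{pic}
\Pic(\overline H)=\alpha^*\Pic(\overline X)\oplus\Z ,
\end{equation}
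where $\alpha^*$ is injective and $\Z$ is generated by half of the branch divisor. Also $\overline H$ is rational, since $\pi$ has a section over $\bar k$.

(a) By \eqref{pic}, the map $\alpha^*$ gives an isomorphism $H^1(k,\Pic(\overline X))\cong H^1(k,\Pic(\overline H))$. Since $H^3(k,\G_m)=0$, the Hochschild--Serre spectral sequence gives
$$\Br(Y)=\Br(H)=\alpha^*\Br(X)+\Br_0(H).$$
Let $(z_v)\in\bigoplus_vA_0(X_v)$ be orthogonal to $\Br(X)$. Write $z_v=\alpha(\eta_v)$ with $\eta_v\in A_0(Y_v)$. Then $(\eta_v)$ is orthogonal to $\Br(Y)$, and we can apply (I) to $\pi:Y\to\PP^1$. By \eqref{sixteen} and Proposition \ref{alpha}, the groups $A_0(Y)$ and $A_0(Y_v)$ are killed by $16$. So $A_0(Y)$ is the degree zero part of $\varprojlim\CH_0(Y)/m$, and $A_0(Y_v)$ injects into $\varprojlim\CH_0'(Y_v)/m$. Hence $(\eta_v)$ comes from some $\eta\in A_0(Y)$, and $(z_v)$ comes from $\alpha(\eta)$.

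(b) By (II), we only have to show that each $c\in\Sh^1(k,S)$ lies in the image of $\Phi$. The group $H^1(k,S)$ is killed by $16$, because $\Pic(\overline X)$ is stably a permutation module over any field over which $X$ contains a line. By restriction and corestriction, we may replace $k$ by an extension of odd degree. By (III) we may therefore assume that $H$ has a rational point $y_0$, corresponding to a subscheme $Z_0\subset X$.

Let $W\to H$ be the twist of the $S$-torsor $\T(Z,Z_0\times H)$ whose fibre at a point $y$ has class $\Phi(\alpha(y)-\alpha(y_0))-c$. Its fibre at $y_0$ has points in all completions of $k$. The type of this torsor is $\alpha^*$, up to sign. So by \eqref{pic} all invertible functions on $\overline W$ are constant, and $\Pic(\overline W)=\Z$ with trivial Galois action. As $\overline W$ is rational, we get $\Br(W^c)=\Br_0(W^c)$.

Consider the rational map $W\dashrightarrow Y\to\PP^1$. Its generic fibre is birational to an $S$-torsor over the complement of $16$ points in the Severi--Brauer threefold of the algebra $A$ of Lemma \ref{four}. This torsor extends to the whole threefold, and the action of the simply connected group $\mathrm{SL}_1(A)$ lifts uniquely to it. It is then a homogeneous space of $S\times\mathrm{SL}_1(A)$. The geometric stabilizers are isomorphic to a parabolic subgroup, so they are connected.

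By (I) there is a zero-cycle $\sum n_iP_i$ of degree one on $W$. Let $y_i\in H(k(P_i))$ be the image of $P_i$. Then $\Phi(\alpha(y_i)-\alpha(y_0))$ is the restriction of $c$ to $k(P_i)$. Taking corestrictions and summing with the coefficients $n_i$, we see that $c$ lies in the image of $\Phi$.
\end{proof}

\section{The case that $k$ is a number field and $n\geq5$}\label{sec:inj}

In \S\ref{moving} we prove a moving lemma for locally trivial cycles on any variety. In \S\ref{torsor} we construct a torsor whose points give rational equivalences on $X$, and we compute its unramified Brauer group. The two are combined in \S\ref{end}.

\subsection{Moving a locally trivial cycle}\label{moving}

\begin{lemma}\label{move}
Let $W$ be a smooth projective geometrically integral variety of dimension $r\geq 1$ over a number field $k$, and let $y_0\in W(k)$. Let $\Omega$ be a nonempty finite set of places. Let $\eta$ be a zero-cycle on $W$ whose class in $\CH_0(W_v)$ is zero for each $v\in\Omega$. Then there is an integer $m$ such that $\eta+my_0$ is rationally equivalent to effective cycles which are arbitrarily close to $my_0$ in $W^{(m)}(k_v)$, for all $v\in\Omega$ at once.
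\end{lemma}

\begin{proof}
\emph{Step 1.} We find sequences of effective cycles $w_i,w_i'$ on $W$, of a fixed degree $d$, such that $w_i-w_i'$ is rationally equivalent to $\eta$, and such that $w_i$ and $w_i'$ have the same limit $c_v\in W^{(d)}(k_v)$ for each $v\in\Omega$.

Fix a projective embedding of $W$. For each $v\in\Omega$, write $\eta$ as a sum of cycles $\dv(g)$, where $g$ is a rational function on an integral curve $C\subset W_v$. Consider one such term. Choose forms $f_1,\dots,f_{r-1}$ over $k_v$ which cut out a $1$-cycle $C+C'$, where $C$ is not a component of $C'$. Write $g=h/h'$ with forms $h,h'$. Choose a form $u$ which vanishes on $C'$ but not on $C$. Choose a form $u'$ of degree $\deg(uh)$ which vanishes on $C$ but on no component of $C'$; this is possible if $\deg u$ is large. Put $s=uh+u'$ and $s'=uh'+u'$. Then the complete intersections defined by $(f_1,\dots,f_{r-1},s)$ and by $(f_1,\dots,f_{r-1},s')$ are finite, and the difference of their cycles is $\dv(g)$.

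At the other places of $\Omega$, choose general forms of the same degrees with $s=s'$. Now approximate all these forms by forms over $k$. The two complete intersections so obtained are rationally equivalent over $k$. Their cycles depend continuously on the forms, since finite complete intersections form a flat family.

Summing over all terms and all $v$, we get sequences of rationally equivalent effective cycles $a_i,a_i'$. Their limits at each $v\in\Omega$ satisfy $a_v-a_v'=\eta$ as cycles. Write $\eta=\eta^+-\eta^-$ with $\eta^{\pm}$ effective, and take $w_i=\eta^++a_i'$ and $w_i'=\eta^-+a_i$.

\emph{Step 2.} We lift these cycles so that their limit lies on a smooth curve.

The cycles $w_i$, $w_i'$, $y_0$ are the images of the three parts of a morphism $\varphi_i:\mathrm{Spec}(E_i)\to W$. Here $E_i$ is a product of \'etale $k$-algebras of degrees $d$, $d$, $1$. A local field of characteristic zero has only finitely many \'etale algebras of a given degree, and $W$ is proper. After passing to a subsequence, we may therefore identify $E_i\otimes k_v$, with its three factors, with a fixed algebra $E_v$, and assume that $\varphi_i$ tends to a point $\varphi_v\in W(E_v)$.

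Let $\xi_v$ be a generator of the $k_v$-algebra $E_v$. For $\epsilon\in k_v^\times$, the pair $(\varphi_v,\epsilon\xi_v)$ embeds $\mathrm{Spec}(E_v)$ in $W_v\times\PP^1$. The image lies in the disjoint union of the lines $P\times\PP^1$, where $P$ runs through the image of $\varphi_v$. As $\epsilon\to0$, it tends in the Hilbert scheme to a subscheme $Z_v$ of this union, supported on $W_v\times\{0\}$. Since $Z_v$ has embedding dimension at most one, it lies on a smooth complete intersection curve $\Gamma_v\subset W_v\times\PP^1$, by Bertini's theorem \cite{KA}. We choose the equations of all the $\Gamma_v$ to have the same large degree $e$. These curves are geometrically connected and have the same genus $\gamma$. Put $m=2\gamma+1$.

Take $\epsilon$ small, then $i$ large, and then $\xi\in E_i$ close to $\epsilon\xi_v$ for all $v\in\Omega$. The pair $(\varphi_i,\xi)$ defines a subscheme $Z=D\sqcup D'\sqcup P$ of $W\times\PP^1$ over $k$, whose three parts lift $w_i$, $w_i'$, $y_0$. It is as close as we like to $Z_v$. The cycles $D$ and $D'$ are both close to $c_v\times\{0\}$, and $P$ is close to $P_0=(y_0,0)$. For large $e$, the forms of degree $e$ vanishing on a subscheme of length $2d+1$ make up a vector bundle on the Hilbert scheme. So by weak approximation in a vector space, $Z$ lies on a smooth complete intersection curve $\Gamma$ over $k$ whose equations are close to those of $\Gamma_v$, for all $v\in\Omega$.

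\emph{Step 3.} Since $m>2\gamma-2$, the linear systems $|D-D'+mP|$ form a projective bundle over the variety of all quadruples $(\Gamma,D,D',P)$. Its fibre at $(\Gamma_v,\,c_v\times\{0\},\,c_v\times\{0\},\,P_0)$ contains the divisor $mP_0$. So its fibre at our global quadruple has $k_v$-points close to $mP_0$. By weak approximation in a projective space, this fibre has a $k$-point close to $mP_0$ for all $v\in\Omega$. The image of this divisor in $W$ is the required cycle.
\end{proof}

\subsection{The unramified Brauer group of a torsor}\label{torsor}

From now on $n\geq5$. Fix $t_0\in\PP^1(k)$ such that $Q_{t_0}$ is smooth. Let $B$ be the variety of quadruples $(t,\ell,\ell',\Pi)$ such that:
\begin{itemize}
\item $Q_t$ is smooth;
\item $\ell\subset Q_t$ and $\ell'\subset Q_{t_0}$ are disjoint lines, neither of which lies in $X$;
\item $\Pi$ is a $\PP^4$ containing $\ell$ and $\ell'$.
\end{itemize}
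Let $B^\circ\subset B$ be the open subset where $\Sigma=X\cap\Pi$ is a smooth surface. The construction of \S\ref{known} gives a torsor
$$\T=\T(\ell\cap X,\ \ell'\cap X)\to B^\circ .$$
The morphism $\T\to\PP^1$ given by $t$ is smooth. We write $B_t$ and $\T_t$ for the fibres over $t$.

\begin{proposition}\label{brauer}
Let $F/k$ be a field extension and let $t\in\PP^1(F)$, $t\neq t_0$. Suppose that $Q_t$ is smooth, and that $Q_t$ and $Q_{t_0}$ contain lines over $F$. Then $B_t$ is $F$-rational and $\Br(\T_t^c)=\Br_0(\T_t^c)$.
\end{proposition}

\begin{proof}
The variety $B_t$ is a projective bundle over an open subset of the rational variety $Y_t\times Y_{t_0}$. In this product, the pairs of lines which meet have codimension $n-2$, and the pairs with a line in $X$ have codimension $3$. So $B_t$ is rational, and $\Br(B_t)=\Br(F)$ by purity. Let $L=F(B_t)$.

\emph{Step 1. Every $\beta\in\Br(\T_t^c)$ comes from a class $\beta_0\in\Br(L)$.}

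Let $\Lambda$ be the geometric Picard group of the generic surface $\Sigma$. The Galois group of $L$ acts on it through a subgroup $G$ of the Weyl group $W(D_5)$. The morphism $B_t\to\Gr(5,V)$ is dominant with geometrically irreducible generic fibre. So $G$ contains the monodromy group of a Lefschetz pencil on a general threefold $X\cap\PP^5$. That group is generated by the reflections in the vanishing cycles, and these span the root lattice $D_5\subset\Lambda$. Hence $G=W(D_5)$.

Modulo $\Br(L)$, the unramified Brauer group of a torsor under the torus with character group $\Lambda$ injects into $\Sh^2_\omega(\Lambda)$ (see \cite[Proposition 9.5]{CTS87}). This is the group of classes in $H^2(G,\Lambda)=H^1(G,\Lambda\otimes\Q/\Z)$ which vanish on all cyclic subgroups. It is zero, as in Klyachko's theorem on generic tori \cite{Kl}. Indeed, let $r_1,\dots,r_5$ be the simple roots and $\sigma_i(x)=x+(x\cdot r_i)r_i$ the simple reflections. A cocycle $a$ whose class vanishes on each $\langle\sigma_i\rangle$ satisfies $a(\sigma_i)=c_ir_i$ with $c_i\in\Q/\Z$. The $r_i$ are linearly independent, so there is $b\in\Lambda\otimes\Q/\Z$ with $b\cdot r_i=c_i$ for all $i$. Then $a$ is the coboundary of $b$.

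\emph{Step 2. The divisors of $B_t$ along which $\Sigma$ is singular.}

Let $\Delta\subset\Gr(5,V)$ be the set of $\Pi$ which are not transverse to $X$. It is irreducible, being the image of a bundle of Schubert varieties over $X$. For general $\Pi\in\Delta$, the surface $\Sigma$ has a single node, and $Q_t\cap\Pi$ and $Q_{t_0}\cap\Pi$ are smooth. To see this, we may cut by a general $\PP^5$ and assume $n=5$. Then $\Delta$ is the dual hypersurface of $X$, and it differs from the duals of $Q_t$ and $Q_{t_0}$ by biduality.

The lines on a quadric in $\PP^4$ form a variety of dimension $3$ if the rank is at least $3$. The dimension is $4$ if the rank is $1$ or $2$, and it is $6$ if the rank is $0$. The $\Pi$ on which a smooth quadric has rank at most $2$ have codimension at least $6$ in $\Gr(5,V)$, and those on which it has rank $0$ have codimension at least $15$. It follows that the inverse image in $B_t$ of a closed subset of $\Gr(5,V)$ of codimension at least $2$ has codimension at least $2$.

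So a prime divisor of $B_t$ along which $\Sigma$ is singular dominates $\Delta$. At its generic point, $\ell$ and $\ell'$ are generic lines on smooth quadric threefolds, and they miss any given curve on the nodal surface.

\emph{Step 3. The class $\beta_0$ is unramified on $B_t$.}

Let $R$ be the local ring of $B_t$ at a point of codimension one. It is enough to find a smooth $R$-model of the generic fibre of $\T_t\to B_t$ whose special fibre is geometrically irreducible. Indeed, the residue of $\beta$ along this special fibre is zero. It is the restriction of the residue of $\beta_0$, and this restriction map is injective. If $\Sigma$ is smooth over $R$, then $\T_t$ itself provides such a model.

Otherwise we are in the situation of Step 2. Let $D$ be the free abelian group on the $16$ lines of the generic surface, and let $M$ be the kernel of $D\to\Lambda$. We get an exact sequence of $L$-tori
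$$1\to S\to P\to T\to1$$
with character groups $\Lambda$, $D$, $M$. By \eqref{explicit}, our torsor is the fibre of $P\to T$ at the point $\varepsilon\in T(L)$ given by
$$\varepsilon(\dv(g))=g(\ell\cap X)/g(\ell'\cap X).$$
All values of $\varepsilon$ are units. Indeed, over any discrete valuation ring dominating $R$, the model $\Sigma$ is normal with integral special fibre. So after scaling, $g$ is invertible outside the closure of the lines. By Step 2, the schemes $\ell\cap X$ and $\ell'\cap X$ miss this closure.

By the Picard--Lefschetz formula, the inertia group acts on $\Lambda$ through a group generated by one reflection. In a standard basis $h,e_1,\dots,e_5$, we may take this reflection to exchange $e_1$ and $e_2$. It then permutes the basis $e_1,\dots,e_5,\,h-e_1-e_2$, which consists of lines. Hence $P=S\times T$ over the fraction field of the strict henselization $R^{sh}$.

Let $\mathcal{P}$ be the N\'eron model of finite type of $P$, whose $R^{sh}$-points form the maximal bounded subgroup. Its special fibre is connected, since $P$ is quasi-trivial. Over $R^{sh}$ it is the product of the corresponding models of $S$ and $T$. So the model of $S$ has a connected special fibre as well. The point $\varepsilon$ extends to the model of $T$, because its values are units. Therefore the closure of our torsor in $\mathcal{P}$ becomes isomorphic over $R^{sh}$ to the model of $S$. This closure is the required $R$-model.

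We conclude that $\beta_0\in\Br(B_t)=\Br(F)$.
\end{proof}

\subsection{Proof of the main theorem}\label{end}

\begin{theorem}\label{inj}
Let $k$ be a number field and $n\geq5$. Then $A_0(X)\to\bigoplus_vA_0(X_v)$ is injective.
\end{theorem}

\begin{proof}
By \eqref{sixteen} we may replace $k$ by an extension of odd degree. By (III) we may then assume that $Y$ has a rational point $y_0$ above a point $t_0$ such that $Q_{t_0}$ is smooth. We use this $t_0$ in \S\ref{torsor}. Let $\Omega$ be a finite set of places containing the infinite and dyadic ones, outside which $q_0=q_1=0$ is a smooth model of $X$.

The fibre $\T_{t_0}$ has a $k$-point. Indeed, take a general $k$-point $(\ell,\ell',\Pi)$ of the rational variety $B_{t_0}$. Then $\ell$ and $\ell'$ lie on the same smooth quadric $Q_{t_0}\cap\Pi$, whose lines form a $\PP^3$. So $\ell\cap X$ and $\ell'\cap X$ are rationally equivalent on $\Sigma$. Since $\T\to\PP^1$ is smooth, the image of $\T(k')$ contains a neighbourhood of $t_0$ in $\PP^1(k')$, for every finite extension $k'$ of every completion of $k$.

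Let $z\in A_0(X)$ be locally trivial. By Proposition \ref{alpha}, applied over $k$ and over the $k_v$, we have $z=\alpha(\eta)$ with $\eta$ locally trivial. By Lemma \ref{move}, the class $\eta$ is represented by $w-my_0$, where $w$ is effective and as close as we like to $my_0$ at the places of $\Omega$. The integer $m$ does not depend on the approximation, and each $k_v$ has only finitely many extensions of degree at most $m$. So we can choose $w$ with the following property. If $y$ is a closed point of $w$, with $F=k(y)$ and $t=\pi(y)\in\PP^1(F)$, then $Q_t$ is smooth and $\T_t$ has a point in every completion of $F$ above $\Omega$.

It is enough to show that $\alpha(y)=\alpha(y_0)$ in $\CH_0(X_F)$ for each such $y$. This is clear if $t=t_0$, so assume $t\neq t_0$.

Let $u$ be a place of $F$ not above $\Omega$. The reductions of $Q_t$ and $Q_{t_0}$ at $u$ have rank at least $n\geq 5$. So over the algebraic closure of the residue field, a general $\Pi$ has smooth intersections with $X$, $Q_t$ and $Q_{t_0}$. Such a $\Pi$ exists over every extension of the residue field of sufficiently large degree. Lift it to the corresponding unramified extension of $F_u$. The two quadric threefolds have good reduction, so they are split, and we can choose general lines $\ell,\ell'$ on them. The surface $\Sigma$ has good reduction, so $A_0(\Sigma)=0$ by (II). Hence $\T_t$ has a point over every unramified extension of $F_u$ of large degree. In particular it has a zero-cycle of degree one over $F_u$.

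Thus $\T_t^c$ has a zero-cycle of degree one over every completion of $F$. By Proposition \ref{brauer}, it is birational to a fibration in torsors under tori over a rational variety, and $\Br(\T_t^c)=\Br_0(\T_t^c)$. By (I), there is a zero-cycle of degree one on $\T_t$.

Let $F'$ be the residue field of a closed point of $\T_t$, and let $(\ell,\ell',\Pi)$ be its image in $B_t$. Then $\Phi(\ell\cap X-\ell'\cap X)=0$. By (II), the cycles $\ell\cap X$ and $\ell'\cap X$ are rationally equivalent on $\Sigma$, and so on $X_{F'}$. Since $Y_t$ and $Y_{t_0}$ are rational, their classes are $\alpha(y)$ and $\alpha(y_0)$. So $\alpha(y)-\alpha(y_0)\in\CH_0(X_F)$ is killed by $[F':F]$. These degrees have greatest common divisor one, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $n=4$, part (a) is Theorem \ref{exact}, and finiteness is contained in (II).

Let $n\geq5$. Then $\overline X$ is rational and $\Pic(\overline X)=\Z$, so $\Br(X)=\Br_0(X)$. Hence the second map of \eqref{complex} is zero, and (b) follows from Theorems \ref{exact} and \ref{inj}.

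The group $A_0(X_v)$ is zero for almost all $v$. At a finite place it is finite, and it is zero if $n\geq6$, by Proposition \ref{local}. At a complex place it is zero. At a real place it is $(\Z/2\Z)^{s_v-1}$ if $X(k_v)\neq\emptyset$, and it is zero otherwise, by \cite{CTI}. This gives the finiteness of $A_0(X)$ and part (c).
\end{proof}

Subtracting a multiple of the zero-cycle of degree two given by (III), we obtain:

\begin{corollary}\label{even}
Let $X$ be as in Theorem \ref{main}. Let $(z_v)$ be a family of zero-cycles on the $X_v$, all of the same even degree, which is orthogonal to $\Br(X)$. Then there is a zero-cycle on $X$ which is rationally equivalent to $z_v$ for every $v$. If $n\geq5$, the orthogonality is automatic and the class of this zero-cycle is unique.
\end{corollary}

We finish with an example without rational points.

\begin{example}
Let $k=\Q(\sqrt2)$ and $n\geq6$. Let $X\subset\PP^n_k$ be defined by
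$$\sqrt2\,x_0^2=x_1^2+x_2^2+\dots+x_n^2,\qquad x_1^2=2x_2^2+3x_3^2+\dots+nx_n^2 .$$
Then $X(k)=\emptyset$ and $\CH_0(X)\cong\Z\oplus\Z/2\Z$.
\end{example}

\begin{proof}
The ratios of the coefficients in the two equations are distinct, so $X$ is smooth. There is no point at the real place where $\sqrt2<0$. At the other real place, $x_0x_1$ does not vanish on $X(\mathbb{R})$, and each sign of $x_0x_1$ gives a sphere. Now apply Theorem \ref{main}(c).
\end{proof}

\begin{remark}
If $X(k)\neq\emptyset$, then Corollary \ref{even} holds in every degree. Our method does not decide whether $X$ has a zero-cycle of odd degree. By the theorem of Amer and Brumer, this is the question whether $X$ has a rational point, and we prove nothing about it. Nor do we treat the conjecture of \cite{CTS81} for del Pezzo surfaces of degree at most three.
\end{remark}

\end{document}
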